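\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{claim}[theo]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\SZK}{\mathsf{SZK}}
\newcommand{\NISZK}{\mathsf{NISZK}}
\newcommand{\UPP}{\mathsf{UPP}}
\newcommand{\dt}{\mathsf{dt}}
\newcommand{\cc}{\mathsf{cc}}
\newcommand{\degsh}{\deg_{\pm}}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\tr}{tr}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\begin{document}
\title{Near-Optimal Separations Between\\ Statistical Zero Knowledge and Unbounded Error}
\author{Claude}
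\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask how hard a problem with a statistical zero knowledge proof can be for unbounded-error algorithms. Bouland, Chen, Holden, Thaler and Vasudevan gave an $n$-bit partial function with a $\NISZK$ protocol of polylogarithmic cost and $\UPP$ query complexity $\tilde\Omega(n^{1/4})$. First, we improve this bound to $n^{1-\eps}$ for every $\eps>0$, so the exponent is optimal. To our knowledge, no bound beyond $\sqrt n$ was known for $\SZK$ even against bounded-error quantum algorithms. Second, we prove the same $n^{1-\eps}$ separation in communication complexity. Third, if the proof system may have cost $n^{\eps}$, we raise both lower bounds to $(1/2-o(1))n$. The constant $1/2$ is optimal in the query model.

The main ingredient is a hardness amplification step that preserves zero knowledge and can be applied to its own output. It encrypts the input by walks in a random graph, after hiding the pointers that earlier steps introduced.
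\end{abstract}

\section{Introduction}

A statistical zero knowledge proof \cite{GMR89} convinces a verifier of a statement through messages that the verifier could have sampled alone, up to negligible statistical error. The problems with such proofs form the class $\SZK$. The subclass $\NISZK$ allows only one message and a common random string. Many problems used in cryptography lie in these classes, so one wants to know how well generic algorithms can solve them.

We consider a very permissive kind of algorithm, which need only be correct with probability greater than $1/2$. This is the class $\UPP$. Our results fall into three groups. Throughout, functions may be partial and logarithms are base two.

\subsection{Group 1: Query Complexity}

\head{Motivation.} Bouland, Chen, Holden, Thaler and Vadudevan's main theorem \cite{BCHTV} is an oracle relative to which $\NISZK\not\subseteq\UPP$. It comes from an $n$-bit function with a $\NISZK$ protocol of cost $\polylog(n)$ and with $\UPP$ query complexity $\tilde\Omega(n^{1/4})$. This leaves open whether a zero knowledge proof always implies an algorithm that is polynomially faster than reading the whole input.

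\head{Additional Context.} The $\UPP$ query complexity of $f$ equals its threshold degree $\degsh(f)$. We know of no published improvement of the exponent $1/4$, and there are two obstacles at $1/2$. The method of \cite{BCHTV} takes a gapped majority of $m$ copies of an $M$-bit function, and gives a bound of at most $\min(m,M)\le\sqrt{mM}$. Moreover, the usual hard problems in $\SZK$ ask about the distribution of a random entry of a list. Approximating its entropy, or its distance from uniform, has quantum query complexity and approximate degree $\tilde\Theta(\sqrt n)$, where the lower bounds are due to Bun, Kothari and Thaler \cite{BKT}.

\head{Our Results.} We obtain the optimal exponent.

\begin{theo}\label{thm:query}
For every $\eps>0$ and all large $n$, there is an explicit function $f$ on $n$ bits that has a $\NISZK$ protocol of cost $\polylog(n)$ and satisfies $\UPP^{\dt}(f)=\degsh(f)\ge n^{1-\eps}$.
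\end{theo}

The degree of the polylogarithm depends on $\eps$. The acceptance probability of a $q$-query quantum algorithm is a polynomial of degree at most $2q$ \cite{BBCMW}. Hence quantum algorithms for $f$ need $n^{1-\eps}/2$ queries, even with postselection. In particular, the quadratic speedup for list problems does not extend to $\SZK$.

\subsection{Group 2: Communication Complexity}

\head{Motivation and Context.} Unbounded-error communication complexity is the logarithm of sign-rank, up to an additive constant \cite{PS86}. The separation $\NISZK^{\cc}\not\subseteq\UPP^{\cc}$ of \cite{BCHTV} also has lower bound $\tilde\Omega(n^{1/4})$.

\head{Our Results.} The optimal exponent is again $1$.

\begin{theo}\label{thm:comm}
For every $\eps>0$ and all large $n$, there is an explicit communication problem $F$ on $n$-bit inputs that has a $\NISZK$ protocol of cost $\polylog(n)$ and satisfies $\UPP^{\cc}(F)\ge n^{1-\eps}$.
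\end{theo}

\subsection{Group 3: Linear Lower Bounds}

\head{Motivation.} Ideally one would have polylogarithmic cost and an $\Omega(n)$ lower bound at once. We do not achieve this. We do reach a linear bound with an arbitrarily small polynomial cost.

\head{Our Results.} In this regime we find the leading constant for query complexity.

\begin{theo}\label{thm:linear}
Fix $\eps>0$ and let $n$ be large.
\begin{enumerate}
\item Some $f$ on $n$ bits has a $\NISZK$ protocol of cost $n^{\eps}$ and $\degsh(f)\ge(1/2-o(1))n$.
\item Some $F$ on $n$-bit inputs has a $\NISZK$ communication protocol of cost $n^{\eps}$ and $\UPP^{\cc}(F)\ge(1/2-o(1))n$.
\item Every $f$ on $n$ bits with a $\NISZK$ protocol of cost $q$ has $\degsh(f)\le n/2+\sqrt{qn}$.
\end{enumerate}
\end{theo}

\subsection{Overview of Our Techniques}

Our function asks for the entropy of a distribution that can be sampled with $\polylog(n)$ adaptive queries. Any such problem is in $\NISZK$ \cite{GSV99}. The samples are much longer than $\log n$ bits, so the algorithms for lists give no useful bound.

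We view the input as a finite automaton. Suppose it has about $RT$ states, and that polynomials of degree $T$ cannot tell high entropy from low entropy. We multiply both the size and the hardness by about $R^{1/4}$. After $L$ rounds the size is about $R^{1+L/4}$ and the hardness is about $R^{L/4}$. A round has three ingredients.

\head{Encrypting bits.} Attach each bit to a source of a random layered graph. Give every other vertex a secret bit, and label each edge with the sum of the bits at its ends. A random walk from a source produces a nearly uniform endpoint, together with the source bit masked by the secret at that endpoint. This is a fresh ciphertext that does not reveal the source. So encryption shifts the entropy of a sampler by a known amount. To learn about $t$ source bits, a polynomial must find about $t$ pairs of merging edges. In a graph of width $N$ this takes degree about $t^{2/3}N^{1/3}$.

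\head{Hiding pointers.} Encryption alone cannot be iterated. A sampler must read the edges of the graph in the clear in order to follow them, so a second encryption does not make merges harder to find. We therefore replace each pointer by the points of a random curve through its target, and store the next layer as a randomly permuted Reed--Muller codeword. The sampler follows all these points and adds up what it finds at the end. We show that a polynomial which reads many of the new pointers, but only $t$ final bits, learns about only $O(t)$ states of the old automaton. It is then enough to encrypt the final bits.

\head{Reducing the error.} These two steps increase the degree to $R^{1/4}T$, with an error of $2^{-\Omega(T)}$. A gapped majority of about $R^{1/4}$ copies, as in \cite{BCHTV}, makes the error exponentially small in the new degree.

\subsection{Other Works and Sources of Ideas}

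Iterated hardness amplification gave near-optimal bounds for $\mathsf{AC}^0$ in the work of Bun and Thaler \cite{BT17} and Sherstov and Wu \cite{SW19}. Their amplifiers use AND and OR gates of large fan-in, which do not preserve $\SZK$.

Hiding an address as a curve in a permuted Reed--Muller code is the idea behind the doubly efficient private information retrieval schemes of \cite{BIPW,CHR}. Our use of it is unconditional. Reaching a point of an extension field by a curve over a subfield appears in \cite{BGKM}. The analysis of the random graph follows the collision and small-range arguments of \cite{AS04,Zha12}. For sign-rank we use Forster's method \cite{For02}, in the spirit of the smoothness arguments of \cite{RS10,SW19}. Bun and Juvekar \cite{BJ26} recently used a similar conditional averaging of inner products on the sphere.

\section{Technical Preliminaries}

\subsection{Complexity Classes}

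In a $\NISZK$ query protocol for $f$, the verifier and the simulator have query access to the input. The \emph{cost} bounds their numbers of queries and the lengths of the proof and of the common random string. We require completeness, soundness and simulation errors of at most $1/n$. In the communication version \cite[Appendix C]{BCHTV}, the verifier and the simulator are two-party protocols, and communication replaces queries.

We use a reduction of Goldreich, Sahai and Vadhan. It consists of repetition and hashing, so it treats the sampler as a black box.

\begin{theo}[{\cite{GSV99}}]\label{thm:gsv}
Let $X$ be a sampler with at most $\ell$ input and output bits, and let $k,s$ be integers. There is a sampler $Z$ that runs in time $\mathrm{poly}(\ell,s)$ with oracle access to $X$, such that the following hold. If $H(X)>k+1$, then $Z$ is $2^{-s}$-close to uniform. If $H(X)<k-1$, then $Z$ is supported on at most a $2^{-s}$ fraction of its range.
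\end{theo}

This gives a $\NISZK$ protocol for distinguishing the two cases. The prover sends a random preimage under $Z$ of the common string, and the simulator outputs $(Z(\rho),\rho)$ for a random seed $\rho$.

We also use the standard fact that distributions on $\ell$-bit strings at statistical distance $\eta\le1/2$ have entropies within $\eta\ell+O(\eta\log(1/\eta))$.

\subsection{Degree, Duality and Reductions}

A \emph{table} $x$ is an element of a finite product set, and its coordinates are its \emph{entries}. Let $\J_d(x)$ be the span of the real functions that depend on at most $d$ entries of $x$. For Boolean entries this is the space of polynomials of degree at most $d$. Two distributions are \emph{$d$-wise indistinguishable} if every function in $\J_d$ has the same expectation under both.

The threshold degree $\degsh(f)$ is the least degree of a polynomial that is positive on $f^{-1}(1)$ and negative on $f^{-1}(0)$. By linear programming duality, $\degsh(f)>d$ if and only if there are $d$-wise indistinguishable distributions $\nu_0,\nu_1$ with $\nu_b$ supported on $f^{-1}(b)$.

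\begin{defi}
A randomized map $x\mapsto x'$ \emph{$\eta$-reduces} a space $\mathcal P'$ of functions of $x'$ to a space $\mathcal P$ of functions of $x$ if there is a linear map $\Lambda\colon\mathcal P'\to\mathcal P$ with
\[
\bigl|\Ex[P(x')]-(\Lambda P)(x)\bigr|\le\eta\|P\|_\infty\qquad\text{for all $x$ and all $P\in\mathcal P'$.}
\]
The norm is taken over all tables $x'$, including those that the map never outputs.
\end{defi}

Composing reductions with errors $\eta_1,\eta_2$ gives error $(1+\eta_1)(1+\eta_2)-1$. Also, suppose a further table $y$ is left unchanged, and $\mathcal Y$ is a space of functions of $y$. Applying $\Lambda$ for each fixed $y$ shows that the map $\eta$-reduces $\mathcal P'\otimes\mathcal Y$ to $\mathcal P\otimes\mathcal Y$. We use both facts freely.

\subsection{Random Low-Degree Extensions}

Let $\K$ be a finite field and $\Gamma\subseteq\K$. A \emph{random extension} of $x\colon\Gamma^m\to\K^c$ is a uniformly random polynomial map $\hat x\colon\K^m\to\K^c$ of individual degree at most $2(|\Gamma|-1)$ that agrees with $x$ on $\Gamma^m$. To extend a table indexed by a subset of $\Gamma^m$, we first fill in zeros. The next lemma is essentially from \cite{JKRS,AW09}.

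\begin{lemma}\label{lm:lde}
For every $Y\subseteq\K^m$, the distribution of $\hat x|_Y$ depends on at most $|Y|$ entries of $x$. Hence random extension $0$-reduces $\J_t(\hat x)$ to $\J_t(x)$.
\end{lemma}
\begin{proof}
Let $(\delta_u)_{u\in\Gamma^m}$ be the Lagrange basis of individual degree less than $|\Gamma|$. Choose $Y'\subseteq\Gamma^m$ with $|Y'|\le|Y|$ such that the vectors $\delta_u|_Y$ for $u\in Y'$ span all the others. For $u\notin Y'$, subtracting a combination of these from $\delta_u$ gives a polynomial $g_u$ with $g_u(u)=1$ and $g_u|_Y=0$. The product $g_u\delta_u$ is $1$ at $u$ and vanishes on $Y$ and on $\Gamma^m\setminus\{u\}$. Adding a multiple of it to $\hat x$ changes $x(u)$ arbitrarily and leaves $\hat x|_Y$ unchanged.
\end{proof}

For each field of characteristic two, fix an $\F_2$-linear map $\tr$ to $\F_2$ with $\tr(1)=1$.

\begin{lemma}\label{lm:code}
Fix $\delta>0$. For large $n$ there are a field $\F$ of characteristic two and size $\polylog(n)$, an integer $m$ with $n\le|\F^m|\le n^{1+\delta}$, an injection $\iota\colon[n]\to\F^m$, and a randomized map from $x\in\bits^n$ to $z\in\bits^{\F^m}$ such that
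\[
x_i=\bigoplus_{\tau\in\F\setminus\{0\}}z(\iota(i)+\tau y)\qquad\text{for all $i\in[n]$ and $y\in\F^m$.}
\]
The map $0$-reduces $\J_t(z)$ to $\J_t(x)$ for every $t$.
\end{lemma}
\begin{proof}
Let $b=\lceil\log\log n\rceil$ and let $c$ be a large constant. Take $|\F|=2^{bc}$, $|\Gamma|=2^{b(c-1)}$ and $m=\lceil\log n/\log|\Gamma|\rceil$. Embed $[n]$ in $\Gamma^m$ and put $z=\tr\hat x$. The total degree of $\hat x$ is at most $2m|\Gamma|<|\F|-1$, so $\hat x$ sums to zero on every line. The last assertion is Lemma~\ref{lm:lde}.
\end{proof}

\subsection{Automata and Linear Samplers}

From now on $R$ is a large power of $16$, and asymptotic notation refers to $R\to\infty$.

An \emph{automaton} with state set $V$ and alphabet $\Sigma$ is a pair $x=(\theta,w)$ of transitions $\theta\colon V\times\Sigma\to V$ and output bits $w\colon V\to\bits$. We regard each of $\theta$, $w$ and $x$ as a table with \emph{one entry per state}. A \emph{probe} is a start state together with a word over $\Sigma$. Its \emph{value} is the output bit of the state reached. When we describe an automaton, unspecified transitions are loops and unspecified output bits are zero.

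\begin{defi}
A \emph{linear sampler} $S$ draws a uniform seed $\rho$ and outputs $\ell$ bits. The $i$th bit is the XOR of a bit determined by $\rho$ and the values of $K_i$ probes determined by $\rho$. The numbers $K_i$ do not depend on $\rho$. We require that all probes have length $O(1)$, and that $|\rho|$, $\ell$, the $K_i$ and the running time are $\polylog(R)$. We write $S^x$ for the output distribution on the automaton $x$.
\end{defi}

\begin{defi}
A \emph{$T$-hard instance} on $(V,\Sigma)$ consists of a linear sampler $S$, an integer $\kappa$, and $T$-wise indistinguishable distributions $\mu_0,\mu_1$ on automata such that, for some $\eta=o(1)$,
\[
\Pr_{x\sim\mu_b}\bigl[\,|H(S^x)-\kappa-b|>\eta\,\bigr]\le2^{-T}\qquad(b=0,1).
\]
\end{defi}

\section{Hardness Amplification for Samplers}\label{sec:amp}

This section proves our main technical result.

\begin{theo}\label{thm:core}
Fix an integer $L\ge0$ and $\delta>0$, and let $T=R^{L/4}\log R$. For all large $R$ there is a $T$-hard instance with $RT\le|V|\le R^{1+\delta}T$ and $|\Sigma|\le R^{\delta}$.
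\end{theo}

The proof uses two transformations. The first makes the transitions almost useless to a polynomial that reads few output bits. The second makes output bits expensive to read.

\begin{prop}[Hiding transitions]\label{prop:hide}
Fix $h\ge1$ and $\delta>0$. Suppose $R\le|V|\le R^{O(1)}$, $|\Sigma|\le R^{1/4}$ and $1\le t\le D\le|V|R^{-3/4}$. There is a randomized map from automata $x$ on $(V,\Sigma)$ to automata $x'=(\theta',w')$ on $(V',\Sigma')$, where $|V|\le|V'|\le|V|^{1+\delta}$ and $|\Sigma'|\le|\Sigma|\polylog(R)$, with the following properties.
\begin{enumerate}
\item[(a)] For every linear sampler $S$ with probes of length at most $h$, there is a linear sampler $S'$ such that $(S')^{x'}=S^x$ always holds.
\item[(b)] The map $O(2^{-t})$-reduces $\J_D(\theta')\otimes\J_t(w')$ to $\J_{(h+1)t}(x)$.
\end{enumerate}
\end{prop}

\begin{prop}[Encrypting outputs]\label{prop:enc}
Fix $0<\delta\le1/20$. Suppose $T\ge\log R$, $RT\le|V'|\le R^{O(1)}$, $\Omega(T)\le t\le T$ and $D=R^{1/4}T$. There is a randomized map from automata $x'=(\theta',w')$ on $(V',\Sigma')$ to automata $x''$ on $(V'',\Sigma'')$, where $|V'|\le|V''|\le|V'|^{1+\delta}$ and $|\Sigma''|\le|\Sigma'|+R^\delta$, with the following properties.
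\begin{enumerate}
\item[(a)] For every linear sampler $S'$ there are a linear sampler $S''$ and an integer $\kappa'$ such that, for every $x'$, with probability at least $1-2^{-T}$,
\[
H\bigl((S'')^{x''}\bigr)=H\bigl((S')^{x'}\bigr)+\kappa'\pm R^{-\Omega(1)}.
\]
\item[(b)] The map $2^{-t}$-reduces $\J_D(x'')$ to $\J_D(\theta')\otimes\J_t(w')$.
\end{enumerate}
\end{prop}

We first derive the theorem, and then prove the propositions in Sections~\ref{sec:hide} and~\ref{sec:enc}.

\subsection{Proof of Theorem~\ref{thm:core}}

We use induction on $L$, for all $\delta$ simultaneously.

\head{The base case.} For $L=0$ the integer $T=\log R$ is even. Take $RT$ states and one letter. Under $\mu_b$, the output bits of $T+2$ fixed states are uniform subject to having parity $b$. The sampler flips a coin. On heads it outputs the XOR of these $T+2$ bits. On tails it outputs the XOR of $T+2$ copies of one probe, which is zero. Its entropy is exactly $b$.

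\head{Increasing the degree.} Take the instance for $L$, with a parameter $\delta_0$ that is small in terms of $L$ and $\delta$. Let $h\ge1$ bound its probe length, and put $t=\lfloor T/(h+1)\rfloor$ and $D=R^{1/4}T$. Our goal is a $D$-hard instance.

Apply Propositions~\ref{prop:hide} and~\ref{prop:enc} in turn, both with parameter $\delta_0$. Let $\mu_b''$ be the distribution of $x''$ when $x\sim\mu_b$. The composed map $O(2^{-t})$-reduces $\J_D(x'')$ to $\J_T(x)$. Since $\mu_0,\mu_1$ are $T$-wise indistinguishable,
\begin{equation}\label{eq:approx}
\bigl|\Ex_{\mu_1''}P-\Ex_{\mu_0''}P\bigr|\le O(2^{-t})\|P\|_\infty\qquad\text{for all }P\in\J_D(x'').
\end{equation}
Call $x''$ \emph{$b$-good} if the entropy of $S''$ on it is within $\eta'$ of $\kappa+\kappa'+b$. For a suitable $\eta'=o(1)$, a sample of $\mu_b''$ is $b$-good with probability at least $1-2^{1-T}$.

\head{Restoring exact indistinguishability.} By \eqref{eq:approx} and the Hahn--Banach theorem, there is a signed measure $\xi$ of total variation $O(2^{-t})$ that agrees with $\mu_1''-\mu_0''$ on $\J_D$. Its positive and negative parts $\xi_+,\xi_-$ have equal mass, because $\J_D$ contains the constants. Normalize $\mu_1''+\xi_-$ and $\mu_0''+\xi_+$ to get distributions $\mu_1^*,\mu_0^*$. These are $D$-wise indistinguishable. A sample of $\mu_b^*$ is $b$-good with probability at least $1-2^{-cT}$, for a constant $c>0$.

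\head{Reducing the error.} Let $\ell$ be the output length of $S''$, and let $m$ be the least power of two that is at least $\ell R^{1/4}\log^2R$. The new automaton is the disjoint union of $m$ independent samples from $\mu_b^*$. The two resulting distributions are $D$-wise indistinguishable. The new sampler outputs a uniform index $i\in[m]$ and a sample of $S''$ on the $i$th copy. Its entropy is $\log m$ plus the average entropy of the copies.

Put $j=\lceil m/(\ell\log R)\rceil\ge R^{1/4}\log R$. The probability that at least $j$ copies are not $b$-good is at most
\[
\binom mj2^{-cTj}\le\bigl(e\ell\log R\cdot2^{-cT}\bigr)^j\le2^{-cTj/2}\le2^{-D},
\]
where we used $T\ge\log R$. Otherwise, since every copy has entropy in $[0,\ell]$, the new entropy is $\log m+\kappa+\kappa'+b\pm o(1)$.

Finally, the number of states satisfies $RD\le m|V''|\le m|V|^{(1+\delta_0)^2}\le R^{1+\delta}D$ when $\delta_0$ is small enough. The alphabet has size at most $R^{\delta_0}\polylog(R)\le R^\delta$. \qed

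\subsection{Hiding Transitions}\label{sec:hide}

The following lemma hides one layer of pointers. A distribution on $[N]^k$ is \emph{$s$-wise uniform} if any $s$ coordinates are independent and uniform.

\begin{lemma}[Pointer Hiding Lemma]\label{lm:pointer}
Let $v=(v_e)_{e\in\mathcal E}$ be a table of \emph{targets} and let $W$ be a table indexed by $[k]\times[N]$. Suppose each possible target $y$ has an associated $s$-wise uniform distribution $\nu_y$ on $[N]^k$, where $1\le s\le k$. Independently draw $p_e\sim\nu_{v_e}$ for each $e$, and uniform permutations $\pi_1,\dots,\pi_k$ of $[N]$. Define tables $\lambda$ and $W'$ by
\[
\lambda_e=(\pi_j(p_{e,j}))_{j\in[k]},\qquad W'(j,\pi_j(u))=W(j,u).
\]
Suppose $1\le t\le D$ and that $\eta:=\bigl(8k(6D/N)^{1/4}\bigr)^s$ satisfies $|\mathcal E|\eta\le1/(6kN)$. Then the map $(v,W)\mapsto(\lambda,W')$ $2^{-t}$-reduces $\J_D(\lambda)\otimes\J_t(W')$ to $\J_t(v)\otimes\J_t(W)$.
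\end{lemma}

We prove the lemma in Section~\ref{sec:pointer}. To use it on consecutive layers, we need polynomials that remain locally decodable after composition. We arrange this by using smaller fields for later layers.

\begin{proof}[Proof of Proposition~\ref{prop:hide}]
Add a letter that fixes every state. We may then assume that all probes have length exactly $h$.

\head{Fields and extensions.} Let $b=\lceil\log\log R\rceil$ and let $c>3$ be a large constant. For $0\le a\le h+1$, let $\K_a$ be the field of size $q_a=2^{bc^{h+1-a}}$. These fields are nested and have size $\polylog(R)$. Put $\K=\K_0$ and fix a primitive element $\omega$ of $\K$.

For $1\le a\le h$, choose $\Gamma_a\subseteq\K$ of size $q_{a+1}^{c-3}$. Put $m_a=\lceil\log|V|/\log|\Gamma_a|\rceil$, and fix an injection $\iota_a\colon V\to\Gamma_a^{m_a}$. Then $N_a:=q_a^{m_a}$ satisfies
\begin{equation}\label{eq:Na}
|V|\le N_a\le q_a|V|^{c/(c-3)}.
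\end{equation}
For $1\le a<h$, take a random extension $(\hat\theta_{a,\alpha})_{\alpha\in\Sigma}$ of the table
\[
\iota_a(v)\mapsto\bigl(\iota_{a+1}(\theta(v,\alpha))\bigr)_{\alpha\in\Sigma}.
\]
Thus $\hat\theta_{a,\alpha}\colon\K^{m_a}\to\K^{m_{a+1}}$. Also take a random extension $\hat w\colon\K^{m_h}\to\K$ of $\iota_h(v)\mapsto w(v)$. All these extensions are independent. The one on $\K^{m_a}$ has total degree at most $2m_a|\Gamma_a|\le q_{a+1}^{c-2}$, because $2m_a\le\log R\le q_{a+1}$.

For a word $\alpha_1\cdots\alpha_h$, define $F_h=\hat w$ and $F_a=F_{a+1}\circ\hat\theta_{a,\alpha_{a+1}}$. Downward induction gives
\begin{equation}\label{eq:deg}
\deg F_a\le q_{a+1}\cdot q_{a+1}^{c-2}=q_a/q_{a+1}.
\end{equation}
The value of the probe $(v,\alpha_1\cdots\alpha_h)$ is $F_1(\iota_1(\theta(v,\alpha_1)))$.

\head{Curves.} Let $s$ be a large constant. Given $y\in\K^{m_a}$, choose a uniform $\gamma\in\K_a[X]^{m_a}$ of degree less than $c^a+s$, subject to $\gamma(\omega)=y$. Let $\nu_y$ be the distribution of $(\gamma(j))_{j\in\K_a}$.

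The minimal polynomial $M$ of $\omega$ over $\K_a$ has degree $c^a$ and no root in $\K_a$. So $\gamma=\gamma_0+M\gamma_1$, where $\gamma_0$ is fixed and $\gamma_1$ is uniform of degree less than $s$. Hence $\nu_y$ is $s$-wise uniform. By \eqref{eq:deg}, $F_a\circ\gamma$ has degree less than $q_a$. Lagrange interpolation therefore gives fixed coefficients $L_{a,j}\in\K$ with
\begin{equation}\label{eq:decode}
F_a(y)=\sum_{j\in\K_a}L_{a,j}F_a(\gamma(j)).
\end{equation}

\head{The new automaton.} Let $\Omega_0=V$, and let $\Omega_a=\K_a\times\K_a^{m_a}$ for $1\le a\le h$. Define tables on these sets by
\[
W_0'(v)=(\iota_1(\theta(v,\alpha)))_\alpha,\qquad
W_a(j,p)=(\hat\theta_{a,\alpha}(p))_\alpha\quad(1\le a<h),\qquad
W_h(j,p)=\hat w(p).
\]
For $a=1,\dots,h$ in turn, apply the map of Lemma~\ref{lm:pointer} to the table $W_a$ and the targets $W'_{a-1}(u)_\alpha$, indexed by $(u,\alpha)\in\Omega_{a-1}\times\Sigma$. Call its output $(\lambda_a,W_a')$.

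The states of $x'$ are the disjoint union of $\Omega_0,\dots,\Omega_h$ and $\Omega_h\times\K$. For $j\in\K_a$, the letter $(\alpha,j)$ takes $u\in\Omega_{a-1}$ to $(j,\lambda_a(u,\alpha)_j)\in\Omega_a$. A letter $\zeta\in\K$ takes $u\in\Omega_h$ to the state $(u,\zeta)$, whose output bit is $\tr(\zeta W_h'(u))$. The size bounds follow from \eqref{eq:Na} when $c$ is large.

\head{Verifying (a).} Each state in $\Omega_a$, for $a\ge1$, is the permuted name of a point of $\K_a^{m_a}$. The successors of a state under the letters $(\alpha,j)$ name the points of a curve through the corresponding target. Apply \eqref{eq:decode} for $a=1,\dots,h$, and then apply $\tr$. This shows that the value of $(v,\alpha_1\cdots\alpha_h)$ is the XOR, over all $j_1\in\K_1,\dots,j_h\in\K_h$, of the values of the probes
\[
\Bigl(v,\ (\alpha_1,j_1)\cdots(\alpha_h,j_h)\,\zeta\Bigr),\qquad\text{where }\zeta=\prod_{a=1}^hL_{a,j_a}.
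\]
There are $q_1\cdots q_h=\polylog(R)$ of them. Substituting them in $S$ gives $S'$.

\head{Verifying (b).} A function in $\J_D(\theta')\otimes\J_t(w')$ lies in
\[
\J_{D|\Sigma|}(\lambda_1)\otimes\cdots\otimes\J_{D|\Sigma|}(\lambda_h)\otimes\J_t(W_h').
\]
We apply Lemma~\ref{lm:pointer} with $k=q_a$, $N=N_a$ and degree $D|\Sigma|=O(N_aR^{-1/2})$. Then $\eta\le R^{-s/9}$. The quantities $|\mathcal E|,k,N$ are at most $R^{O(1)}$, with exponents independent of $s$. So the hypothesis holds for a large constant $s$.

For $a=h,h-1,\dots,1$, the lemma replaces the factor $\J_{D|\Sigma|}(\lambda_a)\otimes\J_t(W_a')$ by $\J_t(W'_{a-1})\otimes\J_t(W_a)$. We end in
\[
\J_t(W_0')\otimes\J_t(W_1)\otimes\cdots\otimes\J_t(W_h),
\]
with total error $O(2^{-t})$. Given $x$, these $h+1$ tables are independent. By Lemma~\ref{lm:lde}, the distribution of any $t$ entries of one of them depends on at most $t$ entries of $x$. Taking expectations gives a function in $\J_{(h+1)t}(x)$.
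\end{proof}

\subsection{Proof of the Pointer Hiding Lemma}\label{sec:pointer}

Let $U$ be uniform on $[N]^k$. For $Z\subseteq[k]\times[N]$, call a function of the vectors $p_e$ \emph{$Z$-symmetric} if it has the following invariance. For each $j$, its value is unchanged when we apply to all the $j$th coordinates a permutation of $[N]$ that fixes $Z_j:=\{u:(j,u)\in Z\}$ pointwise.

\begin{claim}\label{cl:sym}
If $|Z|,|E|\le D$ and $\Phi$ is a $Z$-symmetric function of $(p_e)_{e\in E}$, then
\[
\Bigl|\Bigl\langle\bigotimes_{e\in E}(\nu_{v_e}-U),\Phi\Bigr\rangle\Bigr|\le\eta^{|E|}\|\Phi\|_\infty.
\]
\end{claim}

\begin{proof}
\emph{Extracting $s$ differences from each pointer.} For functions on $[N]^k$, let $A_j$ average over coordinate $j$, and let $\Delta_j=I-A_j$. Write $A_J$ and $\Delta_J$ for products over $j\in J$. Expand the identity as $\sum_J\Delta_JA_{[k]\setminus J}$. Under an $s$-wise uniform $\nu$, the term $J=\emptyset$ gives the expectation under $U$, and terms with $0<|J|<s$ have expectation zero. Grouping the other terms by the $s$ smallest elements of $J$ gives
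\[
\Ex_\nu g-\Ex_Ug=\sum_{|J|=s}\Ex_\nu\bigl[A_{[\max J]\setminus J}\,\Delta_Jg\bigr].
\]
Each summand is $\Ex_{\nu'}[\Delta_Jg]$, where $\nu'$ is $\nu$ with some coordinates outside $J$ resampled. Under $\nu'$ the coordinates in $J$ are still independent and uniform.

Do this for every $e\in E$. The inner product becomes a sum of at most $k^{s|E|}$ terms of the form
\begin{equation}\label{eq:alt}
\Ex_{p,p'}\sum_{\mathcal B\subseteq\mathcal A}(-1)^{|\mathcal B|}\Phi(p^{\mathcal B}).
\end{equation}
Here $\mathcal A$ contains $s$ \emph{slots} $(e,j)$ for each $e\in E$. The vectors $p_e$ are independent, and their coordinates in $\mathcal A$ are independent and uniform. The table $p'$ is a fresh uniform table indexed by $\mathcal A$, and $p^{\mathcal B}$ is $p$ with the slots in $\mathcal B$ replaced from $p'$.

\emph{Cancellation.} Say that a slot $(e,j)\in\mathcal A$ \emph{collides} if $p_{e,j}$ or $p'_{e,j}$ lies in $Z_j$, or equals $p_{e',j}$ or $p'_{e',j}$ for some $e'\ne e$. If $(e,j)$ does not collide, transposing the values $p_{e,j}$ and $p'_{e,j}$ shows that $\Phi(p^{\mathcal B})$ does not depend on whether $(e,j)\in\mathcal B$. The alternating sum is then zero. So \eqref{eq:alt} is at most $2^{s|E|}\|\Phi\|_\infty\Pr[\text{all slots collide}]$ in absolute value.

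\emph{Counting collisions.} Suppose all slots collide, and choose for each a witness, either $Z$ or an index $e'$. For a uniformly random $E_1\subseteq E$, a given slot has its own index in $E_1$ and its witness outside $E_1$ with probability at least $1/4$. Hence there are $E_1\subseteq E$ and a set $\mathcal A_1$ of at least $s|E|/4$ slots of $E_1$ that all collide with $Z$ or with $E\setminus E_1$.

Fix $E_1$ and $\mathcal A_1$, and condition on the values belonging to $E\setminus E_1$. The values of $p$ and $p'$ in $\mathcal A_1$ are independent and uniform. In each slot, one of two values must land in a fixed set of size at most $3D$. This has probability at most $(6D/N)^{s|E|/4}$; note that $6D/N<1$ by the hypothesis on $\eta$. There are at most $4^{s|E|}$ choices of $(E_1,\mathcal A_1)$. Multiplying the factors $k^{s|E|}$, $2^{s|E|}$, $4^{s|E|}$ and $(6D/N)^{s|E|/4}$ gives $\eta^{|E|}$.
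\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:pointer}]
Let $P\in\J_D(\lambda)\otimes\J_t(W')$ with $\|P\|_\infty\le1$. Fix a default value for the entries of $W'$, and let $W'_C$ be $W'$ with all entries outside $C$ set to the default. M\"obius inversion gives
\[
P=\sum_{|C|\le t}P_C,\qquad P_C(\lambda,W')=\sum_{C'\subseteq C}(-1)^{|C\setminus C'|}P(\lambda,W'_{C'}),
\]
where $C$ ranges over subsets of $[k]\times[N]$. The function $P_C$ is bounded by $2^{|C|}$, has degree at most $D$ in $\lambda$, and reads $W'$ only on $C$.

Fix $C$ and condition on the preimage of each element of $C$ under the permutations. Let $Z$ be the set of these preimages. Averaging $P_C$ over the rest of the permutations gives a $Z$-symmetric function $\Phi$ of $(p_e)_e$. It has degree at most $D$, is bounded by $2^{|C|}$, and depends on $W$ only through $W|_Z$. Now expand
\[
\bigotimes_{e\in\mathcal E}\nu_{v_e}=\sum_{E\subseteq\mathcal E}\ \bigotimes_{e\in E}(\nu_{v_e}-U)\otimes\bigotimes_{e\notin E}U.
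\]
The terms with $|E|>D$ annihilate $\Phi$. The contribution of a term with $|E|\le t$ depends only on $v|_E$ and $W|_Z$. Let $\Lambda P$ be the sum of these last contributions, averaged over the conditioning and summed over $C$. It is linear in $P$ and lies in $\J_t(v)\otimes\J_t(W)$.

For $t<|E|\le D$, averaging over the $p_e$ with $e\notin E$ preserves $Z$-symmetry, so Claim~\ref{cl:sym} applies. The total error is at most
\[
\sum_{|C|\le t}2^{|C|}\sum_{i>t}(|\mathcal E|\eta)^i\le(1+2kN)^t(|\mathcal E|\eta)^t\le2^{-t}.\qedhere
\]
\end{proof}

\subsection{Encrypting Outputs}\label{sec:enc}

Consider a directed graph with layers $0,\dots,g$ of $N$ vertices each. Each vertex outside the last layer has $B$ numbered outgoing edges, whose heads are independent and uniform in the next layer. Given $z\in\bits^N$, let $\chi$ equal $z$ on layer $0$ and be uniformly random on all other vertices. Label each edge $(u,u')$ by $\chi(u)\oplus\chi(u')$. The \emph{edge table} has one entry per edge, holding its head and its label.

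We need two facts about this construction. The first says that it protects $z$.

\begin{lemma}\label{lm:graph}
Suppose $1\le t<D$ and $2D^3\le Nt^2$. The map from $z$ to the edge table $\eta$-reduces $\J_D$ to $\J_{2t}(z)$, where $\eta=16D^3\bigl(15D^3/(Nt^2)\bigr)^t$.
\end{lemma}

\begin{proof}
We use an interpolation formula, proved in Appendix~\ref{app}. There are integers $r_j\in[N]$ and reals $c_j$ with $\sum_j|c_j|\le\eta$ such that
\begin{equation}\label{eq:interp}
q(1/N)=\sum_jc_j\,q(1/r_j)\qquad\text{whenever $\deg q\le D$ and $y^{t+1}$ divides $q(y)$.}
\end{equation}

For $r\in[N]$, modify the construction by first choosing a random $r$-subset of each layer, and then drawing the heads from these subsets. The case $r=N$ is the original construction. Let $Q_r(z)$ be the expectation of $P\in\J_D$ under the modified one. Put $\Lambda P=Q_N-\sum_jc_jQ_{r_j}$. Then $|Q_N-\Lambda P|\le\eta\|P\|_\infty$, and it remains to show that $\Lambda P\in\J_{2t}(z)$.

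By linearity, we may assume that $P$ is the indicator that at most $D$ given edges have given heads and labels. Suppose $e_a$ of these edges enter layer $a$, and that they have $d_a$ distinct heads. With $y=1/r$,
\[
Q_r(z)=\psi(z)\prod_{a=1}^g\ y^{e_a-d_a}\prod_{i=0}^{d_a-1}\frac{1-iy}{N-i}.
\]
Here $\psi(z)$ is the probability over $\chi$ of the given labels, which does not depend on $r$. So $Q_r(z)$ is a polynomial in $y$ of degree at most $D$. It is divisible by $y^\mu$, where $\mu=\sum_a(e_a-d_a)$. If $\mu>t$, then $\Lambda P=0$ by \eqref{eq:interp}.

Suppose $\mu\le t$, and consider the connected components of the given edges. If a component contains exactly one source (a vertex of layer $0$), flipping $\chi$ on the whole component preserves its labels. So $\psi$ does not depend on that source bit. A component with $i\ge2$ sources and $v$ vertices has at least $v-1$ edges and at most $v-i$ heads. It therefore contributes at least $i-1\ge i/2$ to $\mu$. Hence $\psi$, and with it $\Lambda P$, depends on at most $2t$ bits of $z$.
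\end{proof}

The second fact says that walks from most sources mix, except with exponentially small probability. Let $P_u$ be the distribution of the endpoint of a random walk from the source $u$. In the rest of this section $U$ is uniform on a layer.

\begin{lemma}\label{lm:mix}
Suppose $g$ is a constant, $B\ge2$ and $B^{g-1}\ge N$. With probability at least $1-2e^{-N/(2g)}$, a uniform source $u$ satisfies $\Ex_u\|P_u-U\|_1=O(B^{-1/2})$.
\end{lemma}

\begin{proof}
Let $q$ be a fixed distribution on a layer, and let $q'$ be its image after one step. Summing variances over the independent edges gives
\[
\Ex\|q'-U\|_2^2\le\|q\|_2^2/B=\bigl(\|q-U\|_2^2+1/N\bigr)/B.
\]
Iterating gives $\Ex\|P_u-U\|_2^2\le3/(NB)$. Let $\bar P_a$ be the distribution at layer $a$ of a walk from a uniform source. The same recursion gives $\Ex\|\bar P_a-U\|_2^2\le2/(NB)$. Call the graph \emph{good} if
\[
\Ex_u\|P_u-U\|_1+\sum_{a<g}\|\bar P_a-U\|_1\le4(g+1)B^{-1/2}.
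\]
By the Cauchy--Schwarz and Markov inequalities, it is good with probability at least $1/2$.

In a product space with $M$ coordinates, the Hamming distance to a set of measure at least $1/2$ exceeds $\Delta$ with probability at most $2e^{-\Delta^2/(2M)}$ \cite{McD89}. Take $M=gNB$ and $\Delta=N\sqrt B$. With the stated probability, our graph differs from a good graph in at most $N\sqrt B$ edges. In the good graph, a walk from a uniform source uses one of these edges with probability at most $B^{-1/2}+\sum_{a<g}\|\bar P_a-U\|_1=O(B^{-1/2})$. Coupling the walks in the two graphs completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:enc}]
Encode $w'$ as $z\in\bits^{\F^m}$ by Lemma~\ref{lm:code}, with parameter $\delta/2$, and let $N=|\F^m|$. Let $B$ be the largest power of two that is at most $R^{\delta/2}$, and let $g=\lceil\log N/\log B\rceil+1=O(1)$. Build the labeled graph for $z$, identifying each layer with $\F^m$.

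\head{The new automaton.} The states of $x''$ are $V'$, the vertices of the graph, and two states $\mathbf 0,\mathbf 1$. Only $\mathbf 1$ has output bit $1$. We keep the transitions $\theta'$ on $V'$, and add the following letters.
\begin{itemize}
\item One letter takes each $u\in V'$ to the source $\iota(u)$.
\item Regard $\F^m$ as $\F_2^{\log N}$, and split its coordinates into $O(1)$ blocks of size at most $\log B$. For each vector supported in one block, a letter adds that vector to the current source. Thus $O(1)$ letters suffice to add any given vector.
\item For each $i\in[B]$, one letter follows the $i$th outgoing edge. Another goes to $\mathbf 0$ or $\mathbf 1$ according to the label of that edge.
\item For each $i\in[\log N]$, a letter takes a vertex of the last layer to $\mathbf 0$ or $\mathbf 1$ according to its $i$th bit.
\end{itemize}
The claimed size bounds hold.

\head{Verifying (a).} The sampler $S''$ draws a seed for $S'$. For each probe of $S'$, ending at a state $u$, it draws a fresh uniform $y\in\F^m$. For each $\tau\ne0$, it then takes an independent random walk from the source $\iota(u)+\tau y$. It outputs the endpoints of all the walks. In addition, it outputs each bit of $S'$ with every probe value replaced by the XOR of all edge labels on the walks of that probe. Every label and every endpoint bit is the value of a probe of constant length, determined by the seed. So $S''$ is a linear sampler.

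Let $Y$ be the output of $S'$ on the same seed. Labels telescope along a walk, and by Lemma~\ref{lm:code} the source bits of a probe add up to $w'(u)$. So the second part of the output is $Y$ masked by values of $\chi$ at the endpoints. For a fixed automaton $x''$, the output of $S''$ is therefore a bijective image of the pair $(Y,\text{endpoints})$.

The number $K$ of walks is fixed and is $\polylog(R)$. Given the seed of $S'$ and the directions $y$, the endpoints are independent. Each source is marginally uniform. So the pair is within distance $K\,\Ex_u\|P_u-U\|_1$ of $Y$ together with $K$ independent uniform vertices. By Lemma~\ref{lm:mix}, this distance is $R^{-\Omega(1)}$ except with probability $2e^{-N/(2g)}\le2^{-T}$. Continuity of entropy gives (a), with $\kappa'=K\log N$.

\head{Verifying (b).} An entry of $x''$ is determined by one entry of $\theta'$ or by $B$ entries of the edge table. Apply Lemma~\ref{lm:graph} with degree $DB$ and with $t_1=\lfloor t/2\rfloor$ in place of $t$. Since $N\ge RT$,
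\[
\frac{15(DB)^3}{Nt_1^2}=O\bigl(R^{-1/4+3\delta/2}\bigr)\le R^{-1/10}.
\]
The error is thus at most $R^{O(1)-t_1/10}\le2^{-t}$, and we reach $\J_D(\theta')\otimes\J_t(z)$. Lemma~\ref{lm:code} reduces this to $\J_D(\theta')\otimes\J_t(w')$.
\end{proof}

\section{Query Separation (Proof of Theorem~\ref{thm:query})}

Write $\mathrm{Ball}(z,d)$ for the Hamming ball of radius $d$ about $z\in\bits^n$, and let $\beta=\binom n{\le d}$ be its size. For a function $p$ on the cube, let $\bar p(z)$ be its average over this ball. As $\bar p$ is an average of translates of $p$, we have $\deg\bar p\le\deg p$. If $\deg p\le d$, then for every $z$,
\begin{equation}\label{eq:extrap}
\|p\|_\infty\le2^d\beta\max_{\mathrm{Ball}(z,d)}|p|.
\end{equation}
Indeed, after translating $z$ to $0$, each of the $\beta$ coefficients of $p$ is a signed sum of at most $2^d$ values in the ball.

Call $f$ \emph{$d$-robustly hard} if there are $d$-wise indistinguishable distributions $\nu_0,\nu_1$ such that $f\equiv b$ on $\mathrm{Ball}(z,d)$ for every $z$ in the support of $\nu_b$. This implies $\degsh(f)>d$, so the next theorem implies Theorem~\ref{thm:query}.

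\begin{theo}\label{thm:robust}
For every $\eps>0$ and all large $n$, there is an explicit function $f$ on $n$ bits that has a $\NISZK$ protocol of cost $\polylog(n)$ and is $d$-robustly hard for some $d\ge n^{1-\eps}$.
\end{theo}

\begin{proof}
Let $L=\lceil8/\eps\rceil$, and let $R$ be the largest power of $16$ with $R^{L/4+2}\le n$. Take the instance of Theorem~\ref{thm:core} with a small $\delta$. Write the automaton as a bit string, reading invalid state names as a default state. Encode this string as $z$ by Lemma~\ref{lm:code}. For small enough $\delta$, the length $N$ of $z$ satisfies $RT\le N\le R^{L/4+2}$. Pad $z$ to $n$ bits with zeros, which will never be read. The resulting distributions $\tilde\mu_0,\tilde\mu_1$ are $T$-wise indistinguishable.

Let $\tilde S$ run $S$, answering each query to a bit of the automaton by the formula of Lemma~\ref{lm:code} with a fresh uniform $y$. For arbitrary $z\in\bits^n$, define
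\[
f(z)=\begin{cases}1&\text{if }H(\tilde S^z)\ge\kappa+2/3,\\ 0&\text{if }H(\tilde S^z)\le\kappa+1/3,\end{cases}
\]
and leave $f$ undefined otherwise.

\head{The protocol.} Twelve independent samples of $\tilde S^z$ have entropy at least $12\kappa+8$ in the first case, and at most $12\kappa+4$ in the second. Theorem~\ref{thm:gsv}, with $k=12\kappa+6$ and $s=\lceil\log^2n\rceil$, gives a $\NISZK$ protocol of cost $\polylog(n)$.

\head{Robustness.} Suppose $z'$ is within distance $T$ of an encoding of $x$. Each position read by the decoder is uniform, so each simulated query errs with probability at most $|\F|T/N\le|\F|/R$. Hence $\tilde S^{z'}$ is within distance $\polylog(R)/R$ of $S^x$, and their entropies differ by $o(1)$. So with probability at least $1-2^{-T}$ over $z\sim\tilde\mu_b$, we have $f\equiv b$ on $\mathrm{Ball}(z,T)$.

\head{The lower bound.} Put $d=\lfloor T/(4\log n)\rfloor=\Omega(n^{L/(L+8)})$, which is at least $n^{1-\eps}$ for large $n$. Let $f_0$ be the restriction of $f$ to the points $z$ for which $f$ is defined and constant on $\mathrm{Ball}(z,d)$. By duality, it suffices to prove $\degsh(f_0)>d$.

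Suppose $p$ has degree at most $d$ and sign-represents $f_0$, and scale it so that $\|p\|_\infty=1$. With probability at least $1-2^{-T}$ over $z\sim\tilde\mu_b$, we have $f_0\equiv b$ on $\mathrm{Ball}(z,d)$. In that case \eqref{eq:extrap} gives $(2b-1)\bar p(z)\ge2^{-d}\beta^{-2}\ge n^{-3d}\ge2^{-3T/4}$. Therefore
\[
0=\Ex_{\tilde\mu_1}\bar p-\Ex_{\tilde\mu_0}\bar p\ge2(1-2^{-T})2^{-3T/4}-2\cdot2^{-T}>0,
\]
a contradiction.
\end{proof}

\section{Communication Separation (Proof of Theorem~\ref{thm:comm})}

The sign-rank of a partial function $F$ on $X\times Y$ is the least rank of a real matrix that is positive on $F^{-1}(1)$ and negative on $F^{-1}(0)$. We use Forster's theorem \cite{For02} in the following form. If $F$ has sign-rank $r$, then there are unit vectors $u_x,v_y\in\mathbb R^r$ such that $\langle u_x,v_y\rangle$ has the required sign wherever $F$ is defined, and $\Ex_x\langle u_x,v_y\rangle^2=1/r$ for every $y$. The usual statement for total functions applies, since a small perturbation of a sign representation defines a total extension of $F$.

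Robust hardness lets us apply this theorem even though the promise may hold on very few inputs.

\begin{lemma}\label{lm:lift}
Let $f$ be a $d$-robustly hard function on $n$ bits. Let $g\colon X\times Y\to\bits^n$ map the uniform distribution to the uniform distribution. For $I\subseteq[n]$, let $M_I$ be the matrix with entries $(-1)^{\sum_{i\in I}g_i(x,y)}$, and put
\[
\xi=\sum_{|I|>d}\frac{\|M_I\|}{\sqrt{|X||Y|}},
\]
where $\|\cdot\|$ is the spectral norm. Then $f\circ g$ has sign-rank at least $1/(2^{d+1}\beta^2\xi)$.
\end{lemma}

\begin{proof}
Let $r$ be the sign-rank, take Forster's vectors, and define
\[
P(z)=\Ex\bigl[\langle u_x,v_y\rangle\bigm|g(x,y)=z\bigr],\qquad
Q(z)=\Ex\bigl[\langle u_x,v_y\rangle^2\bigm|g(x,y)=z\bigr].
\]
The Fourier coefficient of $P$ at $I$ is $\Ex[\langle u_x,v_y\rangle M_I(x,y)]$. By Cauchy--Schwarz, its absolute value is at most $\|M_I\|/\sqrt{|X||Y|}$. The same bound holds for $Q$, using the unit vectors $u_x\otimes u_x$ and $v_y\otimes v_y$. So the degree-$d$ truncations $P^*,Q^*$ are pointwise within $\xi$ of $P,Q$.

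The mean of $Q^*$ is $1/r$. By \eqref{eq:extrap} and $Q\ge0$, every ball of radius $d$ contains a point where $Q\ge1/(r2^d\beta)-\xi$. On $f^{-1}(b)$ we have $(2b-1)P\ge Q\ge0$, because the inner products have the right sign and absolute value at most one. So for $z$ in the support of $\nu_b$,
\[
(2b-1)\overline{P^*}(z)\ge\frac1{r2^d\beta^2}-2\xi.
\]
The polynomial $\overline{P^*}$ has the same mean under $\nu_0$ and $\nu_1$. Hence the right side is at most zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comm}]
Take $f$ on $n$ bits from Theorem~\ref{thm:robust}, with parameter $\eps/2$. Let $k=12\lceil\log n\rceil$. For each $i\in[n]$, Alice holds a bit $a_i$ and a vector $x_i\in\F_2^k$, and Bob holds $y_i\in\F_2^k$. Put $g_i=a_i\oplus\langle x_i,y_i\rangle$.

The output of $g$ is uniform, and $\|M_I\|/\sqrt{|X||Y|}=2^{-k|I|/2}\le n^{-6|I|}$. So $\xi\le n^{-5d}$. Since $2^{d+1}\beta^2\le n^{4d}$, Lemma~\ref{lm:lift} gives sign-rank at least $n^d$. The parties can simulate a query to $g_i$ with $O(\log n)$ bits, so $f\circ g$ has a $\NISZK$ protocol of cost $\polylog(n)$. The inputs have length $O(n\log n)$. Padding and renaming the input length finishes the proof.
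\end{proof}

\section{Linear Lower Bounds (Proof of Theorem~\ref{thm:linear})}

For the first two parts, put $n_0=\lfloor n/\log^3n\rfloor$ and $n_1=n-n_0$. Take $f$ on $n_0$ bits from Theorem~\ref{thm:robust}, with $n_0\ge d\ge n_0^{1-\eps/2}$. We replace each input bit of $f$ by a function that costs $(n/d)\polylog(n)$ to evaluate. The resulting $\NISZK$ cost is at most $n^\eps$ for large $n$.

\head{Part 1.} Let $M\in\F_2^{n_0\times n_1}$ have independent entries, each equal to $1$ with probability $p=(\log n)/d$. With high probability, every row has weight at most $2np$. If $u\in\F_2^{n_0}$ has weight greater than $d$, the coordinates of $M^{\mathsf T}u$ are independent. Each is $1$ with probability at least $(1-e^{-2pd})/2\ge1/2-1/n$. By Hoeffding's inequality,
\[
\Pr\bigl[\,|M^{\mathsf T}u|<n_1/2-2n/\log n\,\bigr]\le\exp(-2n/\log^2n)=o(2^{-n_0}).
\]
Fix $M$ with sparse rows for which this event occurs for no such $u$.

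Define $f'(y_0,y)=f(y_0\oplus My)$ on $\F_2^{n_0}\times\F_2^{n_1}$, and put $\Psi(y_0,y)=(\nu_1-\nu_0)(y_0\oplus My)$. The function $\Psi$ is nonzero, is supported on the domain of $f'$, and agrees with $f'$ in sign. Its Fourier support consists of vectors $(u,M^{\mathsf T}u)$ with $|u|>d$. These all have weight at least $n/2-O(n/\log n)$. So $\Psi$ is orthogonal to all polynomials of smaller degree, and $\degsh(f')\ge n/2-O(n/\log n)$.

\head{Part 2.} Let $k=\lceil n/d\rceil$. Choose uniform $a_{ij},b_{ij}\in\F_2^{n_1}$ for $i\in[n_0]$ and $j\in[k]$. Alice holds $(x_0,x)\in\F_2^{n_0}\times\F_2^{n_1}$, and Bob holds $y\in\F_2^{n_1}$. Put
\[
g_i=x_{0,i}\oplus\bigoplus_{j=1}^k\langle a_{ij},x\rangle\langle b_{ij},y\rangle.
\]
The output of $g$ is uniform, and each $g_i$ costs $k+1$ bits to compute.

For $|I|>d$, the bilinear part of $\sum_{i\in I}g_i$ has matrix $AB^{\mathsf T}$, where $A,B$ are independent uniform matrices with $n_1$ rows and $k|I|\ge n_1$ columns. A uniform binary matrix falls short of full rank by at least $\Delta$ with probability at most $4\cdot2^{-\Delta^2}$, by a union bound over $\Delta$-dimensional subspaces of the kernel. Apply this first to $B$, and then to $AB^{\mathsf T}$, whose rows are independent and uniform in the column space of $B$. Take $\Delta=\lceil\sqrt{2n_0}\rceil$. A union bound over $I$ shows that some choice of vectors makes all these ranks at least $n_1-2\Delta$.

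If the bilinear part has rank $\rho$, then $\|M_I\|/\sqrt{|X||Y|}=2^{-\rho/2}$. Hence $\xi\le2^{n_0-n_1/2+\Delta}$. Since $\beta\le2^{n_0}$, Lemma~\ref{lm:lift} gives sign-rank $2^{n/2-O(n_0)}$.

\head{Part 3.} The argument uses spectral sensitivity, as in \cite{ABKRT}. Let $f$ now be any function with a protocol of cost $q$, and fix $x\in f^{-1}(1)$. Suppose that flipping bit $i$ gives an input in $f^{-1}(0)$. When interacting with the honest prover for $x$, the verifier must query bit $i$ with probability at least $1/3$, or else the same prover would violate soundness. So there are at most $3q$ such indices $i$. Let $A_f$ be the adjacency matrix of the cube edges between $f^{-1}(1)$ and $f^{-1}(0)$. The degrees on the two sides are at most $3q$ and $n$, so $\|A_f\|\le\sqrt{3qn}$.

Let $d=\degsh(f)\ge1$. By duality there is a nonzero $\psi$ that is supported on the domain of $f$, agrees with $f$ in sign, and has Fourier support on sets of size at least $d$. The adjacency matrix $A$ of the cube has eigenvalue $n-2|I|$ on the character of $I$. Therefore
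\[
(n-2d)\|\psi\|_2^2\ge\langle\psi,A\psi\rangle\ge-\langle|\psi|,A_f|\psi|\rangle\ge-\sqrt{3qn}\,\|\psi\|_2^2.
\]
This gives $d\le n/2+\sqrt{qn}$. \qed

\section{Open Problems}

The main remaining question is whether one function can have both polylogarithmic $\NISZK$ cost and threshold degree $\Omega(n)$. By the argument for Part 1 of Theorem~\ref{thm:linear}, threshold degree $n/\polylog(n)$ would suffice. Our construction loses a factor $n^\eps$ in two places. It can afford only a constant number of rounds, and it uses Reed--Muller codes of length $n^{1+\delta}$ to get polylogarithmic locality.

It would also be interesting to know whether threshold degree $n^{1-\eps}$ is possible with cost $O(\log n)$, and whether the constant $1/2$ can be exceeded in the communication model.

\appendix
\section{Missing Proof From Section~\ref{sec:amp}}\label{app}

We prove the interpolation formula \eqref{eq:interp}. Recall that $1\le t<D$ and $2D^3\le Nt^2$.

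\head{The nodes and weights.} Put $M=2D^3$. For $t<j\le D$, let $r_j=\lfloor M/j^2\rfloor\in[N]$ and $a_j=M/r_j$. Since $M\ge j^2(j+1)$, we have $j^2\le a_j\le j^2+j$. In particular, the nodes $y_j=1/r_j$ are distinct.

The polynomial $q(y)/y^{t+1}$ has degree less than $D-t$. Lagrange interpolation at the $D-t$ nodes gives \eqref{eq:interp} with
\[
c_j=\Bigl(\frac{r_j}N\Bigr)^{t+1}\prod_{\substack{t<i\le D\\ i\ne j}}\frac{y_i-1/N}{y_i-y_j}.
\]
As $0\le y_i-1/N\le y_i$ and $r_j/N\le M/(Nj^2)\le1$,
\[
|c_j|\le\Bigl(\frac M{Nj^2}\Bigr)^t\prod_{\substack{t<i\le D\\ i\ne j}}\frac{a_i}{|a_i-a_j|}.
\]

\head{Removing the rounding.} We have $a_i\le i^2(1+1/i)$ and
\[
|a_i-a_j|\ge|i^2-j^2|-\min(i,j)\ge|i^2-j^2|\Bigl(1-\frac1{2|i-j|}\Bigr).
\]
Also $\prod_{i\le D}(1+1/i)=D+1$, and $\prod_{i\le D}(1-\frac1{2i})^{-1}=4^D/\binom{2D}D\le2\sqrt D$. So replacing every $a_i$ by $i^2$ costs a factor of at most $(D+1)\cdot4D\le8D^2$.

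\head{Bounding the product.} Over the full range of indices,
\[
\prod_{\substack{1\le i\le D\\ i\ne j}}\frac{i^2}{|i^2-j^2|}=\frac{2\,(D!)^2}{(D-j)!\,(D+j)!}\le2.
\]
Omitting the factors with $i\le t$ multiplies this by $\prod_{i\le t}(j^2-i^2)/i^2\le j^{2t}/(t!)^2\le(ej/t)^{2t}$. Altogether,
\[
|c_j|\le16D^2\Bigl(\frac{e^2M}{Nt^2}\Bigr)^t\le16D^2\Bigl(\frac{15D^3}{Nt^2}\Bigr)^t.
\]
Summing over the at most $D$ values of $j$ gives $\sum_j|c_j|\le\eta$. \qed

\end{document}
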